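\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheoremstyle{colon}{8pt}{8pt}{\normalfont}{}{\bfseries}{:}{.5em}{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\act}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Def}{\operatorname{Def}}
\renewcommand{\phi}{\varphi}

\begin{document}
\begin{center}
{\LARGE\bf Zariski density of rational curves\\[2mm] on projective hyperk\"ahler manifolds}
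\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract.} We prove that a projective hyperk\"ahler manifold with $b_2\geq7$ and non-maximal Picard rank contains infinitely many uniruled divisors. In particular, its rational curves are Zariski dense. In maximal Picard rank the same holds with at most finitely many exceptions in each deformation class, up to birational equivalence. Together with earlier work, this settles the problem for all projective manifolds of $K3^{[n]}$ and generalized Kummer type. The proof combines a gluing construction with Ratner's theorem, and uses no reduction to positive characteristic.
\end{quote}

\section{Introduction}

In \cite{KV} Kamenova and Verbitsky showed that a projective hyperk\"ahler manifold of Picard rank at least two is not algebraically hyperbolic, assuming the SYZ conjecture in rank two. They conjectured the same in rank one. Much more is expected: the rational curves should not lie in any proper subvariety. For K3 surfaces this was an old conjecture, whose proof was completed by Chen, Gounelas and Liedtke \cite{CGL} using reduction modulo $p$.

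In higher dimension, ample uniruled divisors on manifolds of $K3^{[n]}$ and generalized Kummer type were constructed in \cite{CMP,MP}. Beri, Mongardi and Pacienza \cite{BMP} proved that such a manifold has infinitely many uniruled divisors, unless it has Picard rank one and is defined over $\overline\Q$. We treat this remaining case, and we make no assumption on the deformation type other than $b_2\geq7$. All known examples satisfy this inequality.

\begin{theorem}\label{main}
Let $M$ be a projective hyperk\"ahler manifold with $b_2\geq7$ and Picard rank $\rho<b_2-2$. Then $M$ contains infinitely many uniruled divisors. In particular, the rational curves on $M$ are Zariski dense.
\end{theorem}

Manifolds with $\rho=b_2-2$ need a separate argument.

\begin{theorem}\label{second}
In a deformation class with $b_2\geq7$, the projective manifolds with only finitely many uniruled divisors fall into finitely many birational classes. There are none of $K3^{[n]}$ or generalized Kummer type.
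\end{theorem}

Outside these possible exceptions, Lang's special set is therefore the whole manifold, and algebraic hyperbolicity fails even modulo a proper subvariety. Along the way we obtain the conjecture of \cite{KV} for every $M$ with $b_2\geq7$ (Corollary \ref{exist}). We use the SYZ conjecture, recently proved in the preprints \cite{EM,OA}. For the known deformation types it was established earlier.

Here is the idea. By Ratner's theorem, $M$ is isomorphic in many ways to a small deformation of a manifold $X$ with many automorphisms and many rational curves. These curves do not survive on $M$, because the symplectic form has small nonzero periods on them. However, an arbitrarily long chain of them can be smoothed to a holomorphic disc in $M$, provided that the partial sums of the periods stay small. We attach several such discs to one rational curve in $M$, so that their classes add up to a multiple of the polarization. The result is a new rational curve.

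The use of monodromy orbits to transfer properties from special manifolds goes back to \cite{V2,KLV}; see also \cite{XZ}. Our description of nodes by boundary values follows \cite{RRS}. The covering property in Proposition \ref{cover} is analogous to that of a blender \cite{BD}, and Lemma \ref{discs} is a variant of Duval's form of the Brody lemma \cite{Du}.

\section{Basic notions}

\begin{definition}
A {\em hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$ such that $H^{2,0}(X)$ is spanned by a symplectic form $\sigma$.
\end{definition}

We write $\dim X=2n$, and identify $H_2(X,\Q)$ with $H^2(X,\Q)$ by the Beauville--Bogomolov--Fujiki form $q$. The {\em period} of a class $\beta$ is $\int_\beta\sigma=q(\beta,\sigma)$. For rational $\beta$ it vanishes if and only if $\beta\in\NS(X)_\Q$. The fibres of the Kuranishi family $\mathcal X\to\Def(X)$ are denoted by $(X_t,\sigma_t)$.

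\begin{theorem}[\cite{V1,Ma}]\label{torelli}
The monodromy group has finite index in $O(H^2(X,\Z))$. Two marked manifolds in the same component of the marked moduli space and with the same period point are bimeromorphic. They are isomorphic as marked manifolds if their K\"ahler cones meet.
\end{theorem}

\begin{theorem}[\cite{Bo,AV1,AV2}]\label{cones}
A class in the positive cone is K\"ahler if and only if it is positive on all rational curves. For each deformation class with $b_2\geq7$ there is $N_0$ with the following property. If $X$ is projective and $\NS(X)$ has no vector with $-N_0\leq q<0$, then the K\"ahler cone is the positive cone, and the image of $\Aut(X)$ has finite index in $O(\NS(X))$.
\end{theorem}

\begin{theorem}[\cite{EM,OA}]
A nonzero nef class $f\in\NS(X)$ with $q(f)=0$ is proportional to the pullback of an ample class under a Lagrangian fibration $\pi\colon X\to B$.
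\end{theorem}

Such a fibration is equidimensional, its smooth fibres $A_b$ are abelian varieties, and $H^2(X)\to H^2(A_b)$ has rank one \cite{Mat}. The smooth fibres deform along the Hodge locus of $f$ \cite{Vo}. Locally over the regular values we identify $\pi$ real-analytically with $U\times\R^{2n}/\Z^{2n}\to U$, using a holomorphic section and a flat basis of $H_1(A_b,\Z)$.

\begin{theorem}[\cite{AV4,AC}]\label{parab}
Let $X$ be projective, and let $g\in\Aut(X)$ fix $f$ and act on $\NS(X)$ by a nontrivial unipotent map. After replacing $g$ by a power, it has the local form $(b,x)\mapsto(b,x+\vartheta(b))$, and $\vartheta$ is generically a local diffeomorphism.
\end{theorem}

Let $D\subset X$ be a uniruled prime divisor. Since $\PP^1$ has no holomorphic $1$-forms, a covering family of rational curves in $D$ is tangent to the kernel $\ell=(TD)^\perp$ of $\sigma|_D$. So there is just one such family. Its general members $u\colon\PP^1\to D$ are called {\em rulings}. They are parametrized by a variety $S$ of dimension $2n-2$, on which $\sigma$ induces a symplectic form. We shrink $S$ so that every small deformation of a ruling in $X$ is a ruling. We denote by $D^\circ$ a dense Zariski open set of smooth points over which the universal ruling maps isomorphically to $D$.

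If a ruling $u$ is an immersion, then $(T\PP^1)^\perp/T\PP^1$ has degree zero and is generically generated by sections, so it is trivial. Hence $\sigma(\cdot,du)$ gives an isomorphism
\begin{equation}\label{h1}
H^1(u^*TX)\cong H^1(K_{\PP^1})=\C ,
\end{equation}
and the sections of $u^*TX$ span $T_yD$ at each point $y\in D^\circ$ of the curve.

\begin{definition}
A {\em tree} is a rooted nodal curve of arithmetic genus zero mapping to $X$, whose components are rulings, such that a non-root ruling of a divisor $D$ meets its parent at a point of $D^\circ$ where the parent is transverse to $D$. A tree is {\em attached} to a holomorphic disc $\phi$ if its root meets $\phi$ in the same way, away from the nodes. A tree {\em contains} a disc $\psi$ if $\psi$ is a parametrized round disc on one of its rulings, whose closure avoids the nodes and the point of attachment.
\end{definition}

Transversality means that $\sigma$ does not vanish on the pair of tangent vectors at the node. When $\phi$ is slightly perturbed, an attached tree follows it in a unique way.

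Let $\Delta$ be the unit disc. The space of loops of class $C^{1,1/2}$ in $\C^{2n}$ splits as $E_+\oplus E_-$, according to the nonnegative and negative powers of $z\in\partial\Delta$. We write $\phi=\phi_++\phi_-$ and call $\phi_-$ the {\em polar part}. The {\em action} of a loop $\phi=\sum\phi_kz^k$ in a Darboux ball is the integral of $\sigma$ over a spanning disc in this ball:
$$\act(\phi)=2\pi i\sum_{k\geq1}k\,\sigma(\phi_{-k},\phi_k).$$
For holomorphic $\chi$ with $\chi(0)=0$, for $\zeta\in\Delta$ and for small $\tau$, we get
\begin{equation}\label{neck}
\act\Big(\phi_+(z)+\chi\Big(\frac{\tau}{z-\zeta}\Big)\Big)
=2\pi i\,\tau\big(\sigma(\chi'(0),\phi_+'(\zeta))+O(\tau)\big).
\end{equation}
Suppose that $v$ is a holomorphic map from a sphere with holes, whose boundary loops $v_j$ lie in Darboux balls. Filling the holes in these balls gives a class $\beta$. Since $v^*\sigma=0$,
\begin{equation}\label{stokes}
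q(\beta,\sigma)=\sum_j\act(v_j),
\end{equation}
each loop being oriented as the boundary of its hole.

Maps of class $C^{1,1/2}$ from a sphere with holes to $X$, holomorphic in the interior, form a complex Banach manifold \cite{Fo}. The same holds for maps to the varying fibres $X_t$. At the restriction of a map $u\colon\PP^1\to X$, the polar parts along the holes define a Fredholm map. By Mayer--Vietoris, its differential has kernel $H^0(u^*TX)$ and cokernel $H^1(u^*TX)$.

\section{Main Results}

Fix a projective hyperk\"ahler manifold $M$ with $b_2\geq7$ and an ample class $H$. Let $P\subset V=H^2(M,\R)$ be its period plane. If $\rho<b_2-2$, then $P\cap H^2(M,\Q)$ has dimension at most one, and we let $V_0$ be its orthogonal complement. Otherwise we put $V_0=V$. Let $G=SO^0(V_0)$.

A marked deformation $X$ of $M$ is {\em admissible} if its period plane contains $V_0^\perp$, that is, lies in $G\cdot P$. Then $\NS(X)\subset V_0$. In the Hodge locus of a sublattice of $V_0$ of signature $(1,j)$, $j\leq2$, the admissible points form either the whole locus or a totally real submanifold of maximal dimension. In both cases we can choose them to avoid countably many proper analytic subsets.

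\subsection{Models}

\begin{definition}
A {\em model} is an admissible projective manifold $X$ of Picard rank $3$ which satisfies the hypothesis on $\NS(X)$ in Theorem \ref{cones} and has a non-isotrivial Lagrangian fibration $\pi$.
\end{definition}

For a model, $\Aut(X)$ acts on $\NS(X)$ as a lattice in $O(1,2)$. So no subgroup of finite index fixes a nonzero class, and the orbit of the class $f$ of $\pi$ is dense in the circle of isotropic rays. Also, there is an automorphism $g$ as in Theorem \ref{parab}. All classes of curves lie in the closed positive cone.

\begin{lemma}\label{models}
Let $X$ be admissible, and let $\beta\in\NS(X)$ have $q(\beta)>0$. Then models are dense among the admissible points of the Hodge locus of $\beta$.
\end{lemma}

\begin{proof}
We use congruences, in the spirit of \cite{AV3}. Put $\Lambda=V_0\cap H^2(M,\Z)$. Choose a prime $p\equiv-1\pmod{8\,N_0!\,q(\beta)}$ not dividing the discriminant of $\Lambda$. By quadratic reciprocity $q(\beta)$ is a square modulo $p$, and $-1,\dots,-N_0$ are not. The orthogonal complement of $\beta$ in $\Lambda/p$ has dimension at least $5$, so it contains a totally isotropic plane $\langle\bar f,\bar e\rangle$. Suppose that $f,e\in\Lambda$ reduce to nonzero multiples of $\bar f,\bar e$. Then $q$ takes only square values modulo $p$ on the saturation of $\langle\beta,f,e\rangle$, and so omits $-1,\dots,-N_0$.

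By Meyer's theorem and weak approximation, we can take $f$ isotropic, with direction close to any given real isotropic direction in $V_0$. Thus any admissible point of the Hodge locus of $\beta$ is approximated by a very general admissible point $X'$ of the Hodge locus of some $\langle\beta,f\rangle$. On $X'$ the class $\pm f$ is nef and gives a Lagrangian fibration.

This fibration is not isotrivial. Otherwise its fibres are isogenous to a power $E^n$ of an elliptic curve \cite{KLM}, and $X'$ is dominated by a product $Y\times E^n$. The mixed K\"unneth component of $\sigma$ gives a nonzero morphism of Hodge structures
$$H^2_{tr}(X')\otimes H^1(E)\longrightarrow H^1(Y)(-1).$$
The Hodge group of $H^2_{tr}(X')$ is the special orthogonal group in $b_2-2\geq5$ variables. Hence the Hodge group of $H^2_{tr}(X')\oplus H^1(E)$ is the product of the two Hodge groups, and the left side is irreducible. This is impossible, since it has $h^{3,0}\neq0$.

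Non-isotriviality persists near $X'$ in the Hodge locus of $f$. It remains to take $e$ with direction close to $H^{1,1}(X',\R)$, and a very general admissible point of the Hodge locus of $\langle\beta,f,e\rangle$ near $X'$.
\end{proof}

\begin{lemma}\label{ample}
A model $X$ contains a uniruled prime divisor. Every such divisor has a translate under $\Aut(X)$ whose intersection with the general fibre of $\pi$ has an ample irreducible component.
\end{lemma}

\begin{proof}
Since $b_1(X)=0$, the local system $R^1\pi_*\Q$ is nontrivial, by Deligne's invariant cycle theorem. Since $X$ is simply connected, the pullback of this local system has nontrivial monodromy around some prime divisor $D$, and $\pi(D)$ is a divisor. Pull $\pi$ back to a curve which is transverse to $D$ at a general point, and normalize. We get a family of abelian varieties with bad reduction. Its special fibre has a reduced component $D'$ which is finite over a component of a general fibre of $D\to\pi(D)$. The birational map to the N\'eron model is defined at the generic point of $D'$. If it contracts $D'$, then $D'$ is ruled by Abhyankar's theorem. If not, then $D'$ is birational to a non-complete connected algebraic group, and is again ruled. Hence $D$ is uniruled.

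Next, the geometric generic fibre has only finitely many abelian subvarieties. Indeed, choose locally a rational symplectic basis $\delta_i,\delta'_i$ of $H_1(A_b)$ adapted to a decomposition into simple factors. The $1$-forms $da_i=\int_{\delta_i}\sigma$ and $\int_{\delta_i'}\sigma=\sum_j\tau_{ij}\,da_j$ are closed, the $a_i$ are coordinates on $B$, and the period matrix $(\tau_{ij})$ is block diagonal. So each block depends only on its own coordinates, and two factors can be isogenous only if both are constant. The sum of the constant factors is monodromy invariant, and it is not the whole fibre. It is therefore zero, because the invariant part of $H^2(A_b)$ has rank one. Thus the simple factors are pairwise non-isogenous, as needed.

Now let $D$ be any uniruled prime divisor, and suppose that the second assertion fails. There are infinitely many translates of $D$. Only finitely many fail to dominate $B$, since those lie over the discriminant. A non-ample prime divisor in $A_b$ is invariant under a nonzero abelian subvariety $A'$. So along each of the other translates, the line $\ell$ is contained in one of the finitely many subspaces $(TA')^\perp$.

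Let $\mathcal Z\subset\PP(TX)$ be the Zariski closure of the lines $\ell$ of all translates. It dominates $X$. The spans of the irreducible components of its general fibre form a finite set of proper nonzero subspaces of $T_xX$, depending algebraically and $\Aut(X)$-equivariantly on $x$. They define a finite normal cover of $X$. Its branch divisor is invariant, hence empty, so the cover is trivial by purity. We obtain a proper nonzero saturated subsheaf of $TX$ which is invariant under a subgroup of finite index. Its first Chern class must vanish, contradicting the stability of $TX$.
\end{proof}

Call a disc $\psi$ {\em accessible} from $\phi$ if it is a uniform limit of discs contained in trees attached to $\phi$. This relation is transitive, because attached trees follow small perturbations. A {\em line} in a fibre is a map $z\mapsto x+zr$ with $r\neq0$. Lines are recurrent: $z_jr\to0$ in the fibre for some sequence $z_j\to\infty$.

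\begin{lemma}\label{attach}
Let $X$ be a model, $g$ as in Theorem \ref{parab}, and $D$ a translate as in Lemma \ref{ample}. There is an open set $B'\subset B$ of regular values, whose complement lies in the union of a proper subvariety and countably many smooth real hypersurfaces, with the following property. Let $\phi$ be a disc with $x=\phi(0)\in\pi^{-1}(B')$ and $d\pi(\phi'(0))\neq0$. Then:

(a) for infinitely many $k>0$, rulings of $g^kD$, $g^{k+1}D$ and $g^{k+2}D$ can be attached to $\phi$ at distinct points, which tend to $0$ as $k\to\infty$;

(b) for all $r$ in a basis of $T_xA_{\pi(x)}$, every disc on the line $x+zr$ is accessible from $\phi$, using rulings of $g^kD$ with $k$ arbitrarily large.
\end{lemma}

\begin{proof}
Let $b_0$ be a regular value such that $d\vartheta$ is invertible at $b_0$, the multiples of $\vartheta(b_0)$ are dense in $A=A_{b_0}$, and $D\cap A$ has an ample component $\Theta$ at whose general point $A$ meets $D^\circ$ transversely. The excluded points lie in a set of the stated form. It suffices to prove (a) and (b) over a neighbourhood of $b_0$.

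Let $v\neq0$ be a constant vector field on $A$. As $\Theta$ is ample, $v$ is transverse to it on a dense Zariski open set $\Theta_v\subset D^\circ$, and the conormals of $\Theta$ along $\Theta_v$ span $T^*A$. Under the isomorphism $T^*A\cong T_{b_0}B$ given by $\sigma$, the conormal at $y$ is $d\pi(\ell_y)$. Choose $y_1,\dots,y_n\in\Theta_v$ for which these are independent.

Every line in $A$ meets $\Theta$. Otherwise, by Hurwitz's theorem, so would fail its closure, which is a translate of a real subtorus on which $c_1(\Theta)$ is nonzero. Also, $(\Theta\setminus\Theta_v)+\C v$ has measure zero. So there is $y_0$ such that the lines in direction $v$ through $y_0$, $y_0-\vartheta(b_0)$ and $y_0-2\vartheta(b_0)$ meet $\Theta_v$.

These transverse intersections persist when $b_0$, $v$ and the $y_l$ are slightly moved. By minimality, there is $J$ such that any $J$ consecutive points of a $g$-orbit in $A$ visit given neighbourhoods of all the $y_l$. This also persists for nearby fibres. By compactness of the set of directions $v$, one neighbourhood of $b_0$ serves for all $v$.

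Now let $b=\pi(x)$ lie in this neighbourhood, and put $v=-d\vartheta_b\,d\pi(\phi'(0))\neq0$. For each $l$ there is a sequence of $k\to\infty$ along which $g^{-k}x$ converges to a point $y$ near $y_l$. The local form of $g$ gives
$$g^{-k}\phi(z/k)\longrightarrow y+zv$$
locally uniformly on $\C$. In particular $d\vartheta_b$ is complex linear. For $l=0$ we obtain (a); the points can be taken distinct because lines are recurrent.

For $l\geq1$ we obtain rulings $u_k\to u$ of $D$, with $u(0)$ near $y_l$, such that $g^ku_k$ is attached to $\phi$ at $g^ku_k(0)\to x$. Then
$$g^ku_k(z/k)\longrightarrow x+z\,d\vartheta_b\,d\pi(u'(0)).$$
The $n$ directions so obtained are independent. By recurrence, any disc on such a line is a limit of discs on it which avoid $z=0$. This proves (b).
\end{proof}

Given Darboux coordinates centred at a point, and a small $a>0$, let $\cS$ be the set of holomorphic maps $\phi\colon2\Delta\to\C^{2n}$ with
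$$|\phi(0)|\leq a,\qquad|\phi'(0)|\geq a,\qquad\sup|\phi|\leq10a.$$
It is compact in $E_+$. We call $\phi\in\cS$ {\em inner} if it is holomorphic near $\overline{2\Delta}$ and the three inequalities are strict. The next proposition allows us to prolong a tree indefinitely, with bounded geometry and with prescribed classes.

\begin{proposition}\label{cover}
Let $X$ be a model, $D$ a uniruled prime divisor, and $h\in\NS(X)_\R$ a K\"ahler class. There is an open set $\Omega\subset X$ with the following properties.

(a) A closed positive $(1,1)$-current whose class is isotropic and not in $\NS(X)_\R$ has no mass on $X\setminus\Omega$.

(b) Let $\cS$ be centred at a point of $\Omega$, with $a$ small. There is a basis $\beta_1,\beta_2,\beta_3$ of $\NS(X)_\Q$, spanning a cone with $h$ in its interior, such that for all $\phi\in\cS$ and all $i$ some tree of class $\beta_i$ is attached to $\phi$ at a point of $\Delta$ and contains an inner disc. Its components are rulings of translates of $D$.
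\end{proposition}

\begin{proof}
Take six conjugates $(\pi_i,g_i,D_i,B_i')$ of the data in Lemma \ref{attach}, with distinct isotropic rays $f_i$, such that $h$ is interior to the cone spanned by any five of the $f_i$. Since $f_i^nf_j^n>0$, the fibrations are pairwise transverse at a general point. Let $\Omega$ be the set of $x$ at which they are smooth and pairwise transverse, and $\pi_i(x)\in B_i'$ for at least five values of $i$.

(a) Let $T$ be such a current. All pseudoeffective classes lie in the closed positive cone, in which $[T]$ is extremal. Hence $T$ charges no divisor, and so no proper subvariety. It remains to consider sets $\{r_1=r_2=0\}$, where $r_1,r_2$ are smooth real functions with $\partial r_1,\partial r_2$ independent over $\C$.

Choose functions $\chi_\eps$ with $\chi_\eps''\geq0$, $\chi_\eps''(0)=1$, and $\chi_\eps,\chi_\eps'\to0$ locally uniformly. Then $T\wedge dd^c\chi_\eps(r_j)=dd^c(\chi_\eps(r_j)T)\to0$. So $T\wedge i\partial r_j\wedge\bar\partial r_j$ has no mass on $\{r_j=0\}$. Almost everywhere on $\{r_1=r_2=0\}$, the semipositive Hermitian density of $T$ therefore vanishes on two distinct hyperplanes. Hence it is zero.

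(b) Keep five indices $i$ which are good at the centre of the chart. They are good on the whole chart if it is small. Let $R_i$ be the class of the rulings of $D_i$, and let $\Xi$ be the group generated by all the $g_i^kR_i$. As $q(R_i,f_i)>0$, the classes $g_i^kR_i/k^2$ tend to a positive multiple of $f_i$. Thus $\Xi$ has rank $3$.

First we return to $\cS$, ignoring classes. Let $\phi\in\cS$ and $x=\phi(0)$. For one of two fibrations, say $\pi_1$, we have $d\pi_1(\phi'(0))\neq0$. By Lemma \ref{attach}(b), lines through $x$ spanning the fibre of $\pi_1$ are accessible. They are transverse to the fibres of $\pi_2$, so lines spanning the fibre of $\pi_2$ are accessible too. Together their directions span $T_xX$. Since $|x|\leq a$, one of these lines enters the open ball of radius $a$ arbitrarily near $x$. For small $a$ the lines are almost straight at this scale, so this line carries an inner disc with derivative of length $2a$.

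Hence some tree attached to $\phi$ contains an inner disc. We call it a {\em spine}. The ruling carrying this disc has class $g_i^kR_i$ with $k$ large, so no $\pi_j$ contracts it. By compactness of $\cS$, we may assume that only finitely many classes $\gamma\in\Xi$ of spines occur.

Choose a ball $O$ in the positive cone of $\NS(X)_\R$, centred at a large multiple of $h$, such that every $\overline O-\gamma$ is interior to the cone spanned by the $f_i$. By Lemma \ref{attach}(a), we can attach to the last ruling of a spine, away from its inner disc, three further rulings for each $i$. They have classes $g_i^kR_i$, $g_i^{k+1}R_i$, $g_i^{k+2}R_i$ with $k$ large. We call them {\em teeth}. Since $(g_i-1)^3=0$, the classes $\alpha$ of the teeth generate $\Xi$. For large exponents,
$$\overline O\subset\gamma+\Big\{\sum t_\alpha\alpha\ :\ 0<t_\alpha<1\Big\}.$$
Using compactness again, we may assume that the collection $(\gamma,\{\alpha\})$ has one of finitely many types, and that one can take $\eps\leq t_\alpha\leq1-\eps$ for a fixed $\eps>0$.

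Starting from $\phi$, concatenate $N$ spines. Any of their teeth may be included or omitted. Let $\beta\in\Xi\cap NO$. Write $\beta/N$ as above for each spine, and add up the $N$ expressions. For each type, round the total coefficient of each tooth to an integer. The error is an element of $\Xi$ bounded independently of $N$. The most frequent type occurs a fixed proportion of the time, and its teeth generate $\Xi$. So for large $N$ the error can be absorbed by changing the numbers of teeth of this type.

Thus for one large $N$, every $\beta\in\Xi\cap NO$ is realized from every $\phi\in\cS$. Choose the $\beta_i$ in $\Xi\cap NO$.
\end{proof}

\subsection{Deforming trees}

\begin{lemma}\label{deform}
Let $C$ be a tree in a model $X$, with class $\beta$ and $q(\beta)>0$. Let $U$ be a neighbourhood of $X$ in the Hodge locus of $\beta$. A component $\mathcal C$ through $C$ of the space of stable maps over $U$ admits, near $C$, a finite open map to $U\times\C^{2n-2}$. Its curves sweep out a divisor in every nearby $X_t$.
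\end{lemma}

\begin{proof}
Near a node, a stable map close to $C$ has the form $\phi_+(z)+\chi(\tau/z)$. If the target is $X$, then \eqref{stokes}, applied to one side of the node, shows that the action of the neck is zero. By \eqref{neck}, $\tau=0$. So all small deformations of $C$ in $X$ are trees, and they are determined by their roots.

Fix a small hypersurface transverse to the root at a general point, and $2n-2$ functions on it which are coordinates on its intersection with the ruled divisor. Their values on a curve define a map $\mathcal C\to U\times\C^{2n-2}$, and $C$ is isolated in its fibre. By Ran's bound, $\dim\mathcal C\geq\dim U+2n-2$; see \cite[Proposition 3.1]{CMP} and its proof. So the map is finite and open near $C$. Finally, $X_t$ is not uniruled.
\end{proof}

\begin{corollary}\label{exist}
A multiple of $H$ is the class of an effective divisor on $M$ with uniruled components. In particular, $M$ is algebraically non-hyperbolic.
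\end{corollary}

\begin{proof}
Let $U$ be a ball around $M$ in the Hodge locus of $H$, on which $H$ stays ample. By Lemma \ref{models} it contains a model. Concatenating the trees of Proposition \ref{cover} with $h=H$, we get a tree whose class is proportional to $H$. The component $\mathcal C$ is proper over $U$. The locus swept out by its curves contains no fibre, and by Lemma \ref{deform} it contains a hypersurface. The class of this hypersurface on the fibres is proportional to $H$, as one sees on a very general fibre. Restrict it to $M$.
\end{proof}

\begin{corollary}\label{immersed}
Some model contains a uniruled prime divisor whose rulings are immersions.
\end{corollary}

\begin{proof}
Take $X,g,D$ as in Lemma \ref{attach}, and let $R$ be the class of the rulings. If a ruling $u$ is ramified at $z$, we have a pullback map $H^1(X,\Omega^1)\to H^1(\PP^1,K(-z))$. Its dual
$$c_z\colon H^0(\mathcal O(z))\longrightarrow H^1(X,\Omega^1)^*$$
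sends $1$ to $R$. After shrinking $S$, the pairs $(u,z)$ form finitely many irreducible families covering $S$, with $c_z$ of constant rank on each. If this rank is one, the kernel is spanned by a function with a single zero, and we remove these zeros from $D^\circ$. Any three of the classes $g^kR$ are independent. So for large $k$, neither $g^kR$ nor $g^{-k}R$ lies in the image of $c_z$ for general $(u,z)$.

Attach a ruling of $g^kD$ to a ruling of $D$ at a point of $D^\circ$, with $k$ large. Move the resulting tree $C$ generally; both components then become general rulings. Its class $\beta=R+g^kR$ has positive square. For each ramification point $z$ of $C$, the map $H^0(C,\mathcal O(z))\to H^1(X,\Omega^1)^*$ is injective. Indeed, its image contains $\beta$ and $c_z(\psi)$, where $\psi\neq0$ vanishes at the node. By our choices, $c_z(\psi)\neq0$ and $\beta\notin\operatorname{im}c_z$.

The general member $u_t$ of $\mathcal C$ is irreducible, since $R$ does not stay of type $(1,1)$. By generic smoothness it deforms to first order along every $\kappa\in T_tU\subset H^1(TX_t)$. This means that $u_t^*\kappa$ is the \v Cech coboundary of local vector fields $v_i$ along $u_t$. If $u_t$ is ramified at $z$, the forms $\sigma_t(v_i,du_t)$ vanish at $z$, so $u_t^*(\iota_\kappa\sigma_t)=0$ in $H^1(K(-z))$. The classes $\iota_\kappa\sigma_t$ fill a hyperplane. Hence $c_z$ has rank at most one for $u_t$.

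There is no ramification near the node, where the two branches have independent tangents. Specializing $(u_t,z)$ to $C$ therefore contradicts the injectivity above. So the reducible or ramified curves form a proper analytic subset of $\mathcal C$. For $t$ outside a proper analytic subset of a small $U$, the manifold $X_t$ then has a divisor with immersed rulings. Lemma \ref{models} provides such a $t$ which is a model.
\end{proof}

From now on we fix a model $X$ and a divisor $D$ as in Corollary \ref{immersed}, a K\"ahler class $h\in\NS(X)_\R$, and the set $\Omega$. Darboux charts on $X$ are extended to the fibres $X_t$, holomorphically in $t$.

The next lemma smooths the nodes of a tree with prescribed actions. For a component $R$ of a tree $C$, let $C_R$ be the union of $R$ and its descendants.

\begin{lemma}\label{glue}
Let $C$ be a tree of immersed rulings, attached to $\phi^0\in\cS$ at a point of $\Delta$ and containing an inner disc $\psi^0$. Introduce a complex parameter $c_R$ for each component, with $c_0$ that of the root. There are holomorphic maps
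$$\mathsf P(\phi_+,\psi_-,c,t)\in E_-,\qquad\mathsf Q(\phi_+,\psi_-,c,t)\in\cS\subset E_+,$$
defined near $(\phi^0,0,0,0)$, with the following properties.

(a) $\act(\phi_++\mathsf P)=c_0$, and $\mathsf P=0$ when $c_0=0$.

(b) Suppose that all $c_R\neq0$, and that $c_R+q([C_R],\sigma_t)$ equals $\act(\mathsf Q+\psi_-)$ if $\psi^0$ lies on $C_R$, and $0$ otherwise. Then the loops $\phi_++\mathsf P$ and $\mathsf Q+\psi_-$ bound a holomorphic annulus in $X_t$.

(c) This annulus begins with the neck $\phi_+(z)+\chi(\tau/(z-\zeta))$, where $|z|\leq1$ and $|z-\zeta|\geq|\tau|$. Here $\tau=O(c_0)$, the point $\zeta$ is close to the point of attachment, and $\chi$ is uniformly close on $\Delta$ to a branch of the root, translated to the origin. The number $\sigma(\chi'(0),\phi_+'(\zeta))$ is bounded away from zero.
\end{lemma}

\begin{proof}
First consider a single ruling $u$ attached to a disc $\phi^0$. Choose a coordinate $y$ on it, with the node at $y=0$, such that $|y|\leq1$ is a small disc. We allow several outgoing discs $\Delta_j$ on $u$, and choose one more small disc $\Delta_*$. All these closed discs are disjoint and map to Darboux charts. Let $\Sigma$ be their complement in $\PP^1$. Choose a vector $e$ which is not $\sigma$-orthogonal to $u'$ at the centre of $\Delta_*$.

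The unknowns are a map $v\colon\Sigma\to X_t$ near $u$, and numbers $\zeta,\tau,o$. On $|y|=1$ write $v=v_0+v_-(y)+\chi(y)$, where $v_0$ is constant and $\chi$ has only positive powers. Put $\phi_-(z)=\chi(\tau/(z-\zeta))$. The equations are
\begin{align*}
v_0+v_-(y)&=\phi_+(\zeta+\tau/y)&&\text{on }|y|=1,\\
v_-&=\psi_-^j&&\text{on }\partial\Delta_j,\\
v_-&=oe/z&&\text{on }\partial\Delta_*,\\
\act(\phi_++\phi_-)&=c_0.
\end{align*}
The first one says that $v$ is continued by the neck in (c), with $y=\tau/(z-\zeta)$.

The linearization at $u$ is onto, with finite-dimensional kernel. Indeed, by \eqref{neck}, the last equation determines the variation of $\tau$. By \eqref{h1}, the polar parts can be prescribed modulo a one-dimensional cokernel, which is spanned by $e/z$. Finally, the values at $y=0$ of sections of $u^*TX$ span the tangent space of the ruled divisor, and the variation of $\zeta$ supplies the transverse direction.

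So there is a solution depending holomorphically on $(\phi_+,\psi_-^j,c_0,t)$. Its outputs are $\phi_-$ and the parts $\psi_+^j$ of $v$ on the $\partial\Delta_j$. By \eqref{neck}, $\tau$ is $c_0$ times a unit. In particular $\phi_-=0$ when $c_0=0$.

For a tree, apply this to each component, taking as outgoing discs small discs around its child nodes, and the disc $\psi^0|_\Delta$ if it lies on that component. At each node we require that the output $\phi_-$ of the child be the input $\psi_-^j$ of the parent. The outputs $\phi_-$ vanish identically for $c=0$, so the implicit function theorem solves these equations. Let $\mathsf P$ and $\mathsf Q$ be the two remaining outputs. The map $\mathsf Q$ extends to $2\Delta$ as $v-\psi_-$, and is uniformly close to $\psi^0$ there. Hence it lies in $\cS$.

In the situation of (b), apply \eqref{stokes} to each component. The loop $|y|=1$ has action $-c_R$, and the loop around a child $R'$ has action $c_{R'}$. The hypothesis of (b) then says that the loop $\partial\Delta_*$ has action zero. This action is $o$ times a unit. So $o=0$, and $v$ extends over $\Delta_*$. As all $\tau$ are nonzero, the pieces form an annulus.
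\end{proof}

\subsection{Approaching the model}

In this subsection and in the proof of Theorem \ref{main} we assume $\rho<b_2-2$. Put $W=P^\perp=H^{1,1}(M,\R)$. Let $\mathcal I\subset W$ be the set of nonzero isotropic vectors in the closed positive cone whose orthogonal projection to $\NS(M)_\R$ is ample.

The space $W\cap\NS(M)^\perp$ is nonzero and negative definite. So $\mathcal I$ contains two vectors $H\pm e$, with $e$ in this space. The addition map $\mathcal I\times\mathcal I\to W$ is a submersion at this pair. Therefore $H$ is interior to the cone spanned by finitely many very general vectors of $\mathcal I$. These do not lie in $\NS(M)_\R$.

\begin{proposition}\label{ratner}
Let $\xi\in\mathcal I$ be very general. There are $t_k\to0$ in $\Def(X)$ and isomorphisms $M\cong X_{t_k}$, inducing $\gamma_k\colon H^2(M)\to H^2(X)$, such that:

(a) there are classes $h_k\to h$ in $\NS(X)_\R$ which are of type $(1,1)$ on $X_{t_k}$;

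(b) for some $\lambda_k\to\infty$ and some isotropic $\xi'\notin\NS(X)_\R$ in the closed positive cone of $X$, we have, for all $z$,
$$\gamma_kz/\lambda_k\to q(z,\xi)\,\xi',\qquad\gamma_k^{-1}z/\lambda_k\to q(z,\xi')\,\xi .$$
\end{proposition}

\begin{proof}
We begin with the argument behind the orbit classification of \cite{V2}. Put $P_0=P\cap V_0$. The proper subalgebras of $\mathfrak{so}(V_0)$ containing $\mathfrak{so}(W)$ are among $\mathfrak{so}(W)$, $\mathfrak{so}(W)\oplus\mathfrak{so}(P_0)$, and $\mathfrak{so}(W\oplus l)$ for lines $l\subset P_0$. In each case the derived algebra annihilates exactly a nonzero subspace of $P_0$. Since $P_0$ has no rational vectors, no proper $\Q$-subgroup of $G$ contains $SO^0(W)$.

Let $N_\xi\subset SO^0(W)$ be the unipotent group of maps
$$n_w(z)=z+q(z,\xi)w-q(z,w)\xi-\tfrac12q(w)q(z,\xi)\xi,$$
where $w$ runs through a complement of $\xi$ in $W\cap\xi^\perp$. These groups generate $SO^0(W)$ as $\xi$ varies, and there are only countably many $\Q$-subgroups. So for very general $\xi$, no proper $\Q$-subgroup contains $N_\xi$.

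The monodromy operators in $G$ form a lattice $\Gamma$. By Ratner's theorem \cite{Ra}, the closure of $\Gamma N_\xi$ is $\Gamma F$, where $F\supset N_\xi$ is closed and connected and $F\cap\Gamma$ is a lattice in $F$. The Zariski closure of this lattice is defined over $\Q$ and contains $N_\xi$ \cite{Sh}. So it is $G$. Then the Lie algebra of $F$ is an ideal, and $F=G$.

Let $P_X$ be the period plane of $X$. Choose $g\in G$ with $gP=P_X$ and $\xi'=g\xi\notin\NS(X)_\R$. There are $s_k\to1$ in the stabilizer of $h$ such that $\NS(X)_\R$ projects onto $s_kP_X\cap V_0$. To find them, deform $P_X\cap V_0$ to the graph of a small injective map into the plane $\NS(X)_\R\cap h^\perp$. By density, we can choose $g_k=\gamma_kn_{w_k}$ as close to $s_kg$ as we wish, with $\gamma_k\in\Gamma$ and $w_k\to\infty$. Then $\gamma_kP=g_kP$ is the period plane of some $X_{t_k}$ with $t_k\to0$. The surjectivity of the projections gives (a). The formula for $n_w$ gives (b), with $\lambda_k=-q(w_k)/2$.

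For large $k$, the class $g_kg^{-1}h$ is K\"ahler on $X_{t_k}$. Its preimage under $\gamma_k$ lies in the positive cone of $M$, and its direction tends to that of $\xi$. So its projection to $\NS(M)_\R$ is ample, and it is K\"ahler by Theorem \ref{cones}. Theorem \ref{torelli} now gives the isomorphisms.
\end{proof}

Fix a Hermitian metric on $\mathcal X$ which is K\"ahler on the fibres.

\begin{lemma}\label{discs}
Let $u_k\colon\PP^1\to X_{t_k}$ have areas $a_k\to\infty$, where $t_k\to0$. Suppose that a fixed positive fraction of the area lies in a compact set $Y\subset\mathcal X$. Let $F\subset\PP^1$ be finite. Then, along a subsequence, there are holomorphic maps $m_k\colon\Delta\to\PP^1\setminus F$ converging to a constant, such that $u_k\circ m_k$ converges to a disc $\phi$ in $X$ with $\phi(0)\in Y$ and $\phi'(0)\neq0$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many relatively compact charts of $\mathcal X$, with coordinate functions $w_j$. There is $\eps>0$ such that, for every disc $\psi$ near $X$ with $|d\psi|\leq2$ and $|d\psi(0)|=1$, the image of some $w_j\circ\psi$ contains a disc of radius $2\eps$. By the area formula, we can choose constants $c_j$, depending on $k$, such that only $O(a_k)$ points satisfy $w_j\circ u_k\in c_j+\eps\Z[i]$. Let $F_k$ consist of these points, of $F$, and of $O(a_k)$ further points which become dense as $k\to\infty$.

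Give $\PP^1\setminus F_k$ the hyperbolic metric, locally $|dz|/(1-|z|^2)$. The norm of $du_k$ tends to zero at the punctures, so it attains its maximum. This maximum is less than $2$. Otherwise the universal covering, centred at the maximum and rescaled, would give a disc $\psi$ as above which misses all the grids.

The hyperbolic area is $O(a_k)$. Hence, for a small fixed $c>0$, the set where $|du_k|<c$ does not carry all the area lying in $Y$. Let $m_k$ be the universal covering centred at a point of $u_k^{-1}(Y)$ where $|du_k|\geq c$. The maps $u_k\circ m_k$ form a normal family. The $m_k$ omit increasingly dense sets, so their limits are constant.
\end{proof}

The rulings already present on $M$ may be ramified. To deal with this we need a uniform version of Rouch\'e's theorem.

\begin{lemma}\label{rouche}
Let $\kappa_0\colon(\C^d,0)\to(\C^d,0)$ have an isolated zero of multiplicity $\mu$. There is $c>0$ with the following property. Let $U$ be a polydisc of radius $r<c$, centred at $w_0$ with $|w_0|<c$. Let $\kappa$ be holomorphic on $U$ with $\kappa(w_0)=0$, and suppose that the derivatives of $\kappa-\kappa_0$ of orders $0,\dots,\mu+1$ are bounded by $c$. Then every holomorphic $\kappa'$ with $|\kappa'-\kappa|<cr^\mu$ on $U$ has a zero within $r/2$ of $w_0$.
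\end{lemma}

\begin{proof}
Let $p$ run through the small polynomial maps of degree at most $\mu$. The map $(w,p)\mapsto((\kappa_0+p)(w),p)$ is finite of degree $\mu$. So each coordinate $w_i$ satisfies a monic equation $Q_i(w_i;(\kappa_0+p)(w),p)=0$ of degree $\mu$ with holomorphic coefficients. Consequently
$$|Q_i(w_i;0,p)|\leq\mathrm{const}\cdot|(\kappa_0+p)(w)|.$$
Choose radii between $r/4$ and $r/2$ such that the $i$-th circle about $w_0$ stays at distance at least $\mathrm{const}\cdot r$ from the roots of $Q_i(\,\cdot\,;0,p)$. On the boundary of the resulting polydisc, $|\kappa_0+p|\geq c_1r^\mu$ with $c_1$ independent of $p$. Take for $p$ the Taylor polynomial of $\kappa-\kappa_0$ at $w_0$. The remainder is $O(cr^{\mu+1})$. So $|\kappa|>cr^\mu$ on this boundary if $c$ is small, and Rouch\'e's theorem applies.
\end{proof}

\subsection{Constructing new rational curves}

\begin{proof}[Proof of Theorem \ref{main}]
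Suppose that the union $Z$ of all uniruled divisors on $M$ is a divisor. It is nonempty by Corollary \ref{exist}. Let $D_0$ be a component. Choose very general $\xi_1,\dots,\xi_m\in\mathcal I$ spanning a cone with $H$ in its interior, and apply Proposition \ref{ratner} to each $\xi_\nu$.

\medskip\noindent{\bf Step 1: the central curve.}
Fix $\nu$. We have $q(D_0,\xi_\nu)>0$. Along a subsequence, the currents $[D_0]/\lambda_k$ on $X_{t_k}$ converge to a closed positive current $T$ on $X$, whose class is a positive multiple of $\xi'$. By Proposition \ref{cover}(a), $T$ has no mass outside $\Omega$. The rulings of $D_0$ have area comparable to $\lambda_k$ in $X_{t_k}$.

Give the space $S$ of these rulings its symplectic volume, normalized to total mass one. The average over $S$ of their normalized area measures is the normalization of $[D_0]\wedge\omega_{t_k}\wedge(\sigma_{t_k}\wedge\bar\sigma_{t_k})^{n-1}$, where $\omega_{t_k}$ is the K\"ahler form. Its limit has no mass outside $\Omega$. So there is a compactly supported continuous function $0\leq\chi\leq1$ on $\mathcal X$, whose support meets $X$ inside $\Omega$, such that the limit integral of $1-\chi$ is less than $1/(2m)$. By Fatou's lemma, outside a subset of $S$ of measure less than $1/m$, a ruling has at least half of its area in $\operatorname{supp}\chi$ for infinitely many $k$.

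Choose a ruling $u_0$ of $D_0$, not contained in $\operatorname{Sing}Z$, which has this property for all $\nu$. Apply Lemma \ref{discs} for $\nu=m,m-1,\dots,1$ in turn. Let $F$ consist of $u_0^{-1}(\operatorname{Sing}Z)$ and the limit points in $\PP^1$ obtained so far. For each $\nu$ we get a limit disc centred at a point of $\Omega$. After rescaling, it is an embedded inner disc of a set $\cS_\nu$ to which Proposition \ref{cover}(b) applies. Let $\beta_{\nu,i}$ be the corresponding classes.

We call the trees of that proposition {\em blocks}. By compactness of the $\cS_\nu$, there are finitely many blocks, and constants $\delta>0$ and $L\geq1$, with the following property. For every $\phi\in\cS_\nu$ and every $i$, one of these blocks has class $\beta_{\nu,i}$, and its maps $\mathsf P,\mathsf Q$ are defined for
$$|\phi_+-\phi|\leq\delta,\qquad|\psi_-|,\ |c|,\ |t|\leq\delta .$$
Moreover, in the variables $(\phi_+,\psi_-)$, the map $\mathsf Q$ is $L$-Lipschitz, while $\mathsf P$ has both size and Lipschitz constant at most $L|c_0|$. The last bound follows from Lemma \ref{glue}(a) and Cauchy's estimates.

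\medskip\noindent{\bf Step 2: the equation on the central curve.}
Choose a small disc $\Delta_*\subset u_0^{-1}(D_0^\circ)$, and points $z_0,z_1,z_2\in u_0^{-1}(D_0^\circ)$ outside it, all away from the limit points of Step 1. Choose $e$ as in the proof of Lemma \ref{glue}. For $v\colon\PP^1\setminus\Delta_*\to M$ near $u_0$ and $o\in\C$, let $F(v,o)$ consist of:
\begin{itemize}
\item the loop $v_--oe/z$ on $\partial\Delta_*$;
\item $2n-1$ coordinates of $v(z_0)$, which restrict to coordinates on $D_0$;
\item one coordinate of each of $v(z_1)$ and $v(z_2)$, which restricts to a coordinate on the curve.
\end{itemize}
All coordinates are centred on $u_0$. Since $\chi(u_0^*TM)=2n$, the map $F$ is Fredholm of index zero. Its zero $(u_0,0)$ is isolated. Indeed, on the zero set \eqref{stokes} forces $o=0$. Then $v$ is a parametrized ruling, and it is determined by the remaining conditions.

Write $F=(F',F'')$, where $F'$ is a submersion and $F''$ takes values in $\C^d$. Complete $F'$ to a local chart by a map $w$ to $\C^d$, made from $o$ and finitely many values of $v$ near $\partial\Delta_*$. On $\{F'=0\}$ we have $F''=\kappa_0(w)$, with an isolated zero of multiplicity $\mu$. (If $d=0$, take $\mu=1$ and ignore $w$ and $\kappa_0$ below.) Put
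$$K=4L,\qquad K'=K^{\mu+2},\qquad\eps=\min\Big(\frac{\delta}{20L},\frac1{8K'}\Big).$$

\medskip\noindent{\bf Step 3: the choice of classes.}
Now fix one large index $k$ in each of the $m$ sequences, for $\nu=1,\dots,m$ in turn. Denote the resulting data by $t_\nu,\gamma_\nu,h_\nu$, and the resulting unit disc on the central curve by $\Delta_\nu$. We can arrange the following.

\smallskip
(i) The closed doubled discs $\overline{2\Delta_\nu}$ are disjoint from each other and from $\overline{\Delta_*}$, the $z_j$ and $u_0^{-1}(\operatorname{Sing}Z)$. On each of them $u_0$ is an inner disc $\phi_\nu\in\cS_\nu$. This uses the order in which the limit points were chosen.

(ii) The class $h_\nu$ is a positive combination of the $\beta_{\nu,i}$, and $H$ is a positive combination of the $\gamma_\nu^{-1}h_\nu$.

(iii) Every nonzero rational class in the closed positive cone of $\NS(X)_\R$ has nonzero period on $X_{t_\nu}$. Indeed, by Proposition \ref{ratner}(b), its image under $\gamma_\nu^{-1}$ is uniformly close in direction to $\xi_\nu\notin\NS(M)_\R$.

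(iv) We have $|t_\nu|\leq\delta$, and every class in $\NS(X)_\R$ within distance $d_0$ of the line $\R h_\nu$ has period at most $\eps/L$ on $X_{t_\nu}$. Here $d_0$ is a large constant depending only on the blocks. This is possible because the period vanishes on $h_\nu$ and has norm $O(|t_\nu|)$ on $\NS(X)_\R$.
\smallskip

By (ii), $H=\sum a_{\nu,i}\gamma_\nu^{-1}\beta_{\nu,i}$, where $a_{\nu,i}>0$ and $\sum_ia_{\nu,i}\beta_{\nu,i}\in\R h_\nu$. By Dirichlet's theorem, there are $N$ for which all $Na_{\nu,i}$ are arbitrarily close to positive integers $n_{\nu,i}$. Put $\beta_\nu=\sum_in_{\nu,i}\beta_{\nu,i}$. The class $\sum\gamma_\nu^{-1}\beta_\nu-NH$ is integral and small, so
\begin{equation}\label{sum}
\sum_\nu\gamma_\nu^{-1}\beta_\nu=NH .
\end{equation}
The periods of the $\beta_\nu$ can be made as small as we please, with all earlier choices fixed.

Write each $\beta_\nu$ as an ordered sum of classes $\beta_{\nu,i}$, so that all partial sums stay within a fixed distance of $\R h_\nu$. We will attach to $\Delta_\nu$ a chain of blocks with these classes. The blocks themselves will be chosen one at a time. For a component $R$ of a block, let $c_R$ be minus the period of the sum of $[C_R]$ and, if the outgoing disc lies on $C_R$, the classes of all later blocks. By (iii) and (iv), $0<|c_R|\leq\eps/L$. For the root of the first block, $c_0$ is minus the period of $\beta_\nu$.

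\medskip\noindent{\bf Step 4: solving the gluing equations.}
Remove the discs $\Delta_\nu$ from the central curve, and let $p_1$ be the collection of polar parts of $v$ along their boundaries. Since $\PP^1\setminus\overline{\Delta_*}$ is Stein, $(F',w,p_1)$ is a local chart on the new space of pairs $(v,o)$. On $\{F'=0\}$, the parts $v_+$ on the $\partial\Delta_\nu$ form a map $\mathsf Q_0(w,p_1)\in\prod\cS_\nu$. Also $F''=\kappa(w,p_1)$, with $\kappa(w,0)=\kappa_0(w)$.

Rescale the norms of $w$ and $p_1$ so that $\mathsf Q_0$ and $\kappa$ are defined and Lipschitz on the unit balls, $\mathsf Q_0$ with constant $L$. We treat the $m$ chains together. Let $\mathsf P_j,\mathsf Q_j$ be the products of the maps of their $j$-th blocks; a chain which has ended contributes zero. Then $\mathsf P_j$ has size and Lipschitz constant at most $\eps$. For $\mathsf P_1$ we may replace $\eps$ by any $\eta\leq\eps$, by the choice of $N$.

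The system of depth $k$ is
$$x_1=\mathsf Q_0(w,p_1),\quad x_{j+1}=\mathsf Q_j(x_j,p_{j+1}),\quad p_j=\mathsf P_j(x_j,p_{j+1})\quad(1\leq j\leq k),$$
with $p_{k+1}=0$. Computing the $x_j$ recursively, we write it as $p=\Phi_w(p)$. For $J\in\{K,K'\}$ put $\|p\|_J=\max_jJ^{k-j}|p_j|$. Denote by a dot the difference between two arguments or values for which all the maps are defined. Induction on $j$, using $L/J\leq1/4$ and $\eps J\leq1/8$, gives
\begin{equation}\label{est}
J^{k-j}|\dot x_j|\leq J^k|\dot w|+2L\|\dot p\|_J,\qquad
\|\dot\Phi\|_J\leq\eps J^k|\dot w|+\tfrac12\|\dot p\|_J .
\end{equation}

Take $r\leq\eps$ small, and then $\eta$ small in terms of $r$. By induction on $k$ we construct the first $k$ blocks, a polydisc $U_k$ with centre $w_k$ and radius $r_k=rK^{-k}$, and a holomorphic solution $p^{(k)}(w)$ of depth $k$ on $U_k$, such that
$$\kappa_k(w)=\kappa(w,p_1^{(k)}(w))$$
has a zero $w_{k+1}$ within $r_k/2$ of $w_k$. We start with $w_0=w_1=0$.

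Given these data, the point $x_{k+1}$ of the solution at $w_{k+1}$ lies in $\prod\cS_\nu$. Choose the next blocks according to this point, with the prescribed classes. Note that $U_{k+1}\subset\frac34U_k$, the latter being the concentric smaller polydisc.

Consider the system of depth $k+1$, and the point $p^*=(p^{(k)}(w_{k+1}),0)$. At $w=w_{k+1}$, the vector $\Phi_w(p^*)-p^*$ has only its last entry nonzero, of size at most $\eps$. By \eqref{est}, $\|\Phi_w(p^*)-p^*\|_K\leq2\eps$ on $U_{k+1}$. So $\Phi_w$ is a contraction of the $\|\cdot\|_K$-ball of radius $4\eps$ about $p^*$.

We must check that this ball is in the domain of the maps. On it $|p_j|\leq5\eps$, and by \eqref{est} the point $x_j$ moves by at most $K^{j-k-1}(r+8L\eps)$. Summing over all stages, $x_j$ stays within $2(r+8L\eps)<\delta$ of the point for which its blocks were chosen, as required. This defines $p^{(k+1)}$.

Next compare $p^{(k+1)}(w)$ with $(p^{(k)}(w),0)$ at the same $w\in U_{k+1}$. By \eqref{est} at depth $k$, the second point also lies in the domain. It solves all equations but the last. Hence \eqref{est} with $J=K'$ gives $\|\dot p\|_{K'}\leq2\eps$. For $k\geq1$ we get $|\dot p_2|\leq2\eps K'^{\,1-k}$, and $|\dot p_1|\leq\eta(L|\dot p_1|+|\dot p_2|)$. For $k=0$ we have $|\dot p_1|\leq\eta$ directly. In both cases $|\dot p_1|\leq\eta K'^{-k}$, so
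\begin{equation}\label{kappa}
|\kappa_{k+1}-\kappa_k|\leq\mathrm{const}\cdot\eta\,K^{-(\mu+2)k}\quad\text{on }U_{k+1}.
\end{equation}
Apply Cauchy's estimates to the earlier instances of \eqref{kappa}. On $U_{k+1}$, the derivatives of $\kappa_k-\kappa_0$ of order at most $\mu+1$ are bounded by
$$\mathrm{const}\cdot\eta\sum_{j<k}K^{-(\mu+2)j}r_{j+1}^{-\mu-1}\leq\mathrm{const}\cdot\eta\,r^{-\mu-1},$$
independently of $k$. For small $\eta$, the bound \eqref{kappa} is also less than $c\,r_{k+1}^\mu$ for every $k$, with $c$ as in Lemma \ref{rouche}. That lemma gives the zero $w_{k+2}$, and completes the induction.

\medskip\noindent{\bf Step 5: the new curves.}
When all chains have ended, we have a solution of the gluing equations with $F=0$. In the last block of each chain $\psi_-=0$, so its outgoing loop has action zero and bounds a holomorphic disc. In any other block, the action of the outgoing loop is the parameter $c_0$ of the next block. Thus Lemma \ref{glue}(b) applies to every block, and each chain is a holomorphic disc in $X_{t_\nu}\cong M$ filling the hole $\Delta_\nu$.

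Computed with the form $\sigma$ of $M$, the action of its boundary is $-q(\gamma_\nu^{-1}\beta_\nu,\sigma)$. By \eqref{sum} these actions add up to zero. So \eqref{stokes} on the central curve gives $o=0$, and the hole $\Delta_*$ is filled too. We have obtained a holomorphic map $\PP^1\to M$.

Its image is not contained in $Z$ if $r$ and $\eta$ are small. Otherwise let $r,\eta\to0$, and look at the first neck of the first chain. There $\phi_+\to\phi_1$ and $\tau\to0$. By Lemma \ref{glue}(c) and Montel's theorem, $Z$ contains a limit disc $y\mapsto\phi_1(\zeta)+\chi(y)$ with $\sigma(\chi'(0),\phi_1'(\zeta))\neq0$. But by (i), $\phi_1(\zeta)$ is a smooth point of $Z$, and the tangent space of $Z$ there is $\sigma$-orthogonal to the ruling $u_0$. This is a contradiction.

Finally, keep all the blocks fixed, and give the $2n-1$ coordinates of $v(z_0)$ arbitrary small values instead of zero. The solution persists, because it was obtained from a contraction and from Rouch\'e's theorem. The resulting rational curves are not contained in $Z$, and they pass through points whose $2n-1$ coordinates fill an open set. Rational curves on $M$ form countably many algebraic families, and $M$ is not uniruled. So one of these families sweeps out a divisor not contained in $Z$. This contradicts the definition of $Z$.
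\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Suppose that $M$ has only finitely many uniruled divisors. By Theorem \ref{main}, $\rho=b_2-2$. A subgroup of finite index in $\Bir(M)$ fixes each of these divisors, and so fixes $H$ by Corollary \ref{exist}. Hence $\Bir(M)$ is finite.

By \cite[Theorem 6.18]{Ma}, the group of monodromy Hodge isometries is the semidirect product of the image of $\Bir(M)$ and the group generated by reflections in prime exceptional divisors. So these reflections generate a subgroup of finite index in $O(\NS(M))$. By Nikulin's theorem \cite{Ni}, in a given rank at least $3$ there are only finitely many hyperbolic lattices with this property, up to scaling. The reflections are integral on $H^2(M,\Z)$, so the squares of their primitive vectors are bounded. This bounds the scaling.

It follows that the rank two lattice $P\cap H^2(M,\Z)$ has bounded discriminant. Such sublattices form finitely many monodromy orbits. By Theorem \ref{torelli} there are finitely many birational classes.

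For $K3^{[n]}$ and generalized Kummer type, the case $\rho\geq2$, and in particular $\rho=b_2-2$, is covered by \cite{BMP}, and for surfaces by \cite{CGL}.
\end{proof}

\begin{remark}
We expect that there are no exceptions in Theorem \ref{second}, and that the rational curves are dense in the classical topology. Our construction needs small nonzero periods, which do not exist in maximal Picard rank. The assumption $b_2\geq7$ is used in Lemma \ref{models}.
\end{remark}

\end{document}
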